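\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathsf G}
\newcommand{\M}{\mathrm M}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}[theorem]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[$W^{2,p}$ regularity of the Dirichlet problem]{Whitney resolution and $W^{2,p}$ regularity of the Dirichlet problem on open sets}
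\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the bounded open sets $\Omega\subset\R^d$ on which the solution of $-\Delta u=f$ with zero boundary values satisfies $\|\nabla^2u\|_p\lesssim\|f\|_p$. No regularity of the boundary is assumed when $p>d/2$, a range containing every $p>1$ in the plane and $p=2$ in dimension three. The remaining exponents are covered under the capacity density condition. For $f\geq0$, the $L^p$ norm of the Hessian is shown to be comparable to that of $f$ plus that of a positive paraproduct, whose symbol measures how far the distance to the boundary is from being affine on Whitney balls. On uniform domains with the capacity density condition, and thus on all Lipschitz domains, the characterization reduces to a single tree Carleson measure condition.
\end{abstract}
\maketitle

\section{Introduction}

The Calder\'on-Zygmund inequality bounds the Hessian of a function by its Laplacian in $L^p(\R^d)$, $1<p<\infty$. If $\G$ denotes the Green operator of the Dirichlet Laplacian on a bounded open set $\Omega\subset\R^d$, its counterpart up to the boundary is
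\begin{equation}\label{CZ}\tag{$\mathrm{CZ}_p$}
\|\nabla^2\G f\|_{L^p(\Omega)}\leq C\|f\|_{L^p(\Omega)},\qquad f\in L^p(\Omega).
\end{equation}
This estimate holds on $C^{1,1}$ domains \cite[Ch.\ 9]{GT} and, for $p\leq2$, on all convex domains \cite{Ka,Ad,Fr}. On the other hand, Jerison and Kenig \cite{JK} found a $C^1$ domain on which it fails for every $p$. Smoothness of the boundary therefore does not decide the matter, and the problem is to determine the open sets for which \eqref{CZ} is true.

This article solves the problem for all bounded open sets when $p>d/2$, and for all $1<p<\infty$ when the complement of $\Omega$ satisfies the capacity density condition. The answer is that \eqref{CZ} is equivalent to the boundedness of one positive operator, built from $\G$ and from the distance to the boundary. The summary below describes the results, the earlier work, and the origin of the method.

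\subsection{Summary of the main results and comparison with past literature}
Let $\delta(x)=\dist(x,\partial\Omega)$. In a half-space, $\delta$ is an affine function with gradient of length one. We measure the deviation from this model by
\begin{equation}\label{e:alphaintro}
\alpha(x)=\frac1{\delta(x)}\inf\left\{\avg{\delta-L}_{B(x,\delta(x)/2)}:\ L\text{ affine},\ |\nabla L|=1\right\},
\end{equation}
where $\avg{F}_B$ is the average of $|F|$ over $B$. Here is an abbreviated form of Theorem \ref{thm:main} and Corollary \ref{cor:char} in \S\ref{sec:res}. The normalization in the statement only discards removable polar pieces of the boundary.

\begin{theorem*}
Let $\Omega\subset\R^d$ be a bounded open set, normalized so that $B\setminus\Omega$ is nonpolar for each ball $B$ centered on $\partial\Omega$, and let $d/2<p<\infty$. If $0\leq f\in C_c^\infty(\Omega)$ and $u=\G f$, then
\[
\|\nabla^2u\|_{L^p(\Omega)}\sim\|f\|_{L^p(\Omega)}+\left\|\frac{\alpha u}{\delta^2}\right\|_{L^p(\Omega)},
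\]
with constants depending only on $d$ and $p$. In particular, \eqref{CZ} holds if and only if $f\mapsto\alpha\delta^{-2}\G f$ is bounded on $L^p(\Omega)$.
\end{theorem*}

Under the capacity density condition the same holds for every $1<p<\infty$, once the function $\delta$ under the average in \eqref{e:alphaintro} is replaced by a directional mean of distances, see Definition \ref{def:gauge}. One case is left open: for $d\geq3$, $p\leq d/2$, and sets failing the capacity density condition, we prove only that our condition is sufficient.

\subsubsection*{Sufficient conditions in rough domains}
The known results fall into three groups. Sign conditions on the curvature give \eqref{CZ} for $p\leq2$, as in the convex case cited above. For isolated corners the admissible exponents are computed from the opening angle \cite{Gr}. Finally, there are smallness conditions. For $p=2$ they go back to Maz'ya \cite{Ma}, who compared the curvature of the boundary with capacity; see \cite{CM} for a nonlinear version.

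The closest earlier work is that of Maz'ya and Shaposhnikova \cite[Ch.\ 14]{MS}. They obtain $W^{2,p}$ estimates when the boundary is locally a graph with small norm in a Sobolev multiplier space, show that smallness cannot simply be dropped, and prove converse statements under a priori regularity of the boundary. We know of no earlier necessary and sufficient condition valid in the whole Lipschitz class. Our condition involves no sign, smallness or graph assumption.

\subsubsection*{A testing theorem on uniform domains}
Let $\Omega$ be a uniform domain with the capacity density condition, and let $h$ be the Green potential of a fixed bump function. Corollary \ref{cor:tree} shows that \eqref{CZ} holds exactly when the measure $\dd\nu=(\alpha h/\delta^2)^p\dd x$ is finite and
\[
\sum_{Q\subset R}\left[\frac{\ell(Q)^{2-\frac dp}}{h_Q}\,\nu(\Sh(Q))\right]^{p'}\lesssim\nu(\Sh(R)).
\]
Here $Q,R$ are dyadic cubes near the boundary, $\Sh(Q)$ is the Carleson region in $Q$, and $h_Q$ is the value of $h$ at a corkscrew point of $Q$. Thus only the geometry of $\Omega$ and the size of one solution are involved. When $h\sim\delta$, the condition says that $\alpha/\delta$ is a first order tree Carleson measure of the kind used in \cite{ARS,PT,DGW}.

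Two further consequences are recorded. The validity of \eqref{CZ} passes to all smaller exponents, see Corollary \ref{cor:down}. For $p>d$, a $C^1$ domain satisfies \eqref{CZ} if and only if $\alpha/\delta\in L^p(\Omega)$, see Theorem \ref{thm:super}.

\subsubsection*{The method and its sources}
The plan of the proof comes from Di Plinio, Green and Wick \cite{DGW}, who extend the $T(P)$ theorem of Prats and Tolsa \cite{PT}. They resolve a singular integral on a domain along a Whitney decomposition, into a part that is always bounded and paraproducts that carry the effect of the boundary. The coefficients of the top, noncancellative, paraproducts are then summed along chains of cubes, which leads to the tree Carleson condition of Arcozzi, Rochberg and Sawyer \cite{ARS}. We follow this plan for $\nabla^2\G$.

The theorems of \cite{DGW} do not apply here, since the kernel of $\nabla^2\G$ need not satisfy the standard estimates near a rough boundary. In their place we prove two estimates. The bounded part is controlled by differentiating along the level sets of a regularized distance, after a penalization that makes this legitimate on any open set. The necessity of the paraproduct bound comes from Taylor's formula along rays.

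Several ingredients are classical: tangential differentiation, regularized distances \cite{Li}, the mean distance of Davies \cite{Da}, and the use of supersolutions in weighted $L^p$ inequalities \cite{DH}. Comparisons between the Green function and a distance function also appear in \cite{Az,DM}, where they are used to detect rectifiability.

\subsection*{Notational conventions}
Throughout, $d\geq2$ and $\Omega\subset\R^d$ is bounded and open. Functions are real valued. Those defined on $\Omega$, including derivatives taken in $\Omega$, are extended by zero. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, $p'$ for the dual exponent, $\M$ for the uncentered Hardy-Littlewood maximal operator, and $\M_qF=(\M|F|^q)^{1/q}$. A cube $Q$ has sidelength $\ell(Q)$ and concentric dilates $aQ$. For $y\in\Omega$ and $0<t<1$, set $B_t(y)=B(y,t\delta(y))$.

\subsubsection*{A note on constants}
We write $A\lesssim B$ for $A\leq CB$, and $A\sim B$ when both $A\lesssim B$ and $B\lesssim A$. In \S\ref{sec:tool}, \S\ref{sec:dom} and the proof of Theorem \ref{thm:main}, the constant $C$ depends only on $d$, on the exponents, and on the capacity density constant when that condition is assumed. Elsewhere it may also depend on $\Omega$ and on the function $h$.

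\section{The toolbox of Green potentials on open sets}\label{sec:tool}

\subsection{Green potentials and capacity}\label{ss:green}
We use the following facts from classical potential theory, for which we refer to \cite{AG}. The operator $\G$ has a nonnegative symmetric kernel $\G(x,y)$ and is bounded on $L^p(\Omega)$. The set $I$ of irregular boundary points is polar, and so has Hausdorff dimension at most $d-2$. Consequently,
\begin{equation}\label{e:rays}
\text{for each }z\in\R^d,\text{ almost every open ray from }z\text{ misses }I.
\end{equation}
If $0\leq f\in C_c^\infty(\Omega)$, then $\G f$ is bounded and smooth in $\Omega$ and tends to zero at each point of $\partial\Omega\setminus I$. It is the increasing limit of the Green potentials of $f$ in smooth open sets $\Omega'\Subset\Omega$ exhausting $\Omega$.

Call $\Omega$ \emph{reduced} if $B\setminus\Omega$ is nonpolar for every ball $B$ centered on $\partial\Omega$. The union of all open balls $B$ with $B\setminus\Omega$ polar is a reduced open set, which differs from $\Omega$ by a polar set. Passing to it changes neither $\G$ nor the validity of \eqref{CZ}, so there is no loss in working with reduced sets.

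The \emph{capacity density condition} (CDC) requires that, for all $\xi\in\partial\Omega$ and $0<r\leq\diam\Omega$, there be a probability measure $\mu$ on $\overline{B(\xi,r)}\setminus\Omega$ with
\begin{equation}\label{e:cdc}
\sup_{w\in\R^d}\int k\left(\frac{|w-z|}{r}\right)\dd\mu(z)\leq C,\qquad
k(s)=\begin{cases}s^{2-d},&d\geq3,\\ \log(1/s),&d=2.\end{cases}
\end{equation}
Such a measure does not charge polar sets. The condition holds for domains with exterior corkscrews and for simply connected planar domains.

\begin{remark}
Estimate \eqref{CZ} is equivalent to the boundedness of $\G:L^p(\Omega)\to W^{2,p}(\Omega)$. Indeed, let $f$ be a test function and $u=\G f$. Almost every line in a given direction $e$ misses $I$, and then $u$ vanishes at both ends of each component of its intersection with $\Omega$. Rolle's theorem gives $\|\partial_eu\|_p\leq\diam(\Omega)\|\partial_e^2u\|_p$.
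\end{remark}

\subsection{Flatness coefficients}
For $y\in\Omega$ and $e\in S^{d-1}$, let $t(y,e)=\inf\{t>0:y+te\notin\Omega\}$. The \emph{mean distance} $\mathfrak d$ is defined by
\[
\mathfrak d(y)^{-3}=c_d\int_{S^{d-1}}t(y,e)^{-3}\dd e,\qquad c_d^{-1}=\int_{S^{d-1}}(e_1)_+^3\dd e.
\]
It agrees with $\delta$ in a half-space. Since $t(y,e)\geq\delta(y)$, we always have $\mathfrak d\gtrsim\delta$.

\begin{definition}\label{def:gauge}
A \emph{gauge} is one of the two functions $m=\delta$ and $m=\min\{\mathfrak d,4\delta\}$. In both cases $m\sim\delta$. The associated \emph{flatness coefficient} and \emph{paraproduct} are
\[
\alpha(x)=\frac1{\delta(x)}\inf\left\{\avg{m-L}_{B_{1/2}(x)}:\ L\text{ affine},\ |\nabla L|=1\right\},\qquad
\Pi f=\frac{\alpha}{\delta^2}\,\G f.
\]
The triple $(\Omega,p,m)$ is \emph{admissible} in either of the following cases.
\begin{itemize}
\item[(A1)] $\Omega$ is reduced, $d/2<p<\infty$, and $m=\delta$.
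\item[(A2)] $\Omega$ satisfies the CDC, $1<p<\infty$, and $m=\min\{\mathfrak d,4\delta\}$.
\end{itemize}
\end{definition}

Note that $\alpha$ is upper semicontinuous and that $\alpha\lesssim1$.

\subsection{Whitney localization}
Let $\W$ be the family of maximal dyadic cubes $W\subset\Omega$ with $\dist(W,\partial\Omega)\geq400\sqrt d\,\ell(W)$. The cubes $3W$ have bounded overlap, and
\begin{equation}\label{e:whit}
\delta(y)\sim\ell(W),\qquad 3W\subset B_{1/100}(y),\qquad y\in3W.
\end{equation}
Fix a partition of unity $0\leq\theta_W\in C_c^\infty(2W)$ with $|\nabla^j\theta_W|\lesssim_j\ell(W)^{-j}$. Fix also a smooth radial function $\eta\geq0$ of integral one supported in $B(0,\frac12)$, and let $\eta_W=\ell(W)^{-d}\eta(\cdot/\ell(W))$. Given a gauge $m$, define the regularized distance and its defect by
\[
\varrho=\sum_{W\in\W}\theta_W\,(m*\eta_W),\qquad
a=\left||\nabla\varrho|^2-1\right|+\delta|\nabla^2\varrho|+\delta^2|\nabla^3\varrho|.
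\]

\begin{lemma}\label{l:rho}
We have $\varrho\sim\delta$ and $|\nabla^j\varrho|\lesssim_j\delta^{1-j}$. Moreover,
\begin{equation}\label{e:aalpha}
\sup_{B_{1/10}(y)}a\lesssim\inf_{B_{1/5}(y)}\alpha\lesssim1,\qquad y\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from $m\sim\delta$. Convolution with $\eta_W$ fixes every affine function $L$, so that $\varrho-L=\sum_W\theta_W\,((m-L)*\eta_W)$. By \eqref{e:whit},
\[
|\nabla^j(\varrho-L)(z)|\lesssim_j\delta(z)^{-j}\avg{m-L}_{B_{1/100}(z)}.
\]
If $z\in B_{1/10}(y)$ and $x\in B_{1/5}(y)$, then $B_{1/100}(z)\subset B_{1/2}(x)$ and the radii are comparable. Use $j=1,2,3$ and take the infimum over $L$ with $|\nabla L|=1$.
\end{proof}

\subsection{Cancellative and top components}
The next lemma plays the role of the splitting in \cite{DGW} between cancellative wavelets and top wavelets.

\begin{lemma}\label{l:split}
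Let $0\leq f\in C_c^\infty(\Omega)$ and $1<p<\infty$. Define $f^\sharp=\sum_W(\theta_Wf)*\eta_W$. Then $0\leq f^\sharp\in C_c^\infty(\Omega)$ and
\begin{gather}
0\leq\G f^\sharp\leq\G f,\qquad\|\nabla^2\G(f-f^\sharp)\|_p\lesssim\|f\|_p,\label{e:split1}\\
\sup_{B_{1/6}(y)}\left(f^\sharp+\delta|\nabla f^\sharp|\right)\lesssim\avg{f}_{B_{1/5}(y)},\qquad y\in\Omega.\label{e:split2}
\end{gather}
\end{lemma}

\begin{proof}
Let $N$ be the fundamental solution of $-\Delta$. By the mean value property, $N-N*\eta_W$ is nonnegative and vanishes outside $B(0,\ell(W)/2)$. Hence
\[
v_W=(N-N*\eta_W)*(\theta_Wf)
\]
is nonnegative, smooth, and supported in $3W$. It follows that $\G(f-f^\sharp)=\sum_Wv_W\geq0$. The Calder\'on-Zygmund inequality on $\R^d$ gives $\|\nabla^2v_W\|_p\lesssim\|\theta_Wf\|_p$, and bounded overlap yields \eqref{e:split1}. Finally, \eqref{e:whit} shows that $f^\sharp(z)+\delta(z)|\nabla f^\sharp(z)|\lesssim\avg{f}_{B_{1/100}(z)}$, which implies \eqref{e:split2}.
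\end{proof}

\section{Pointwise domination of the paraproduct}\label{sec:dom}

This section shows that a nonnegative function with zero boundary values can be nearly affine only where the boundary is nearly flat, with linear dependence between the two errors.

\begin{proposition}\label{p:dom}
Let $(\Omega,p,m)$ be admissible. Fix $q\in(d/2,p)$ in case \textup{(A1)}, and let $q=1$ in case \textup{(A2)}. For every $0\leq f\in C_c^\infty(\Omega)$,
\[
\Pi f(x)\lesssim\M_q(\nabla^2\G f)(x),\qquad x\in\Omega.
\]
\end{proposition}

\subsection{Main line of proof of Proposition \ref{p:dom}}
Write $u=\G f$ and $g=|\nabla^2u|$, and fix $x$ with $u(x)>0$. By translation, dilation and homogeneity, we may assume that $x=0$ and $\delta(0)=u(0)=1$. Setting $E=\M_qg(0)$, we must show that $\alpha(0)\lesssim E$. As $\alpha\lesssim1$, we may also assume that $E$ is smaller than any given constant. Put
\[
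B=B(0,\tfrac12),\qquad L(y)=1+\nabla u(0)\cdot y,\qquad\zeta=|u-L|+|\nabla u-\nabla L|.
\]
Integration along rays from the origin gives
\begin{equation}\label{e:zeta}
\avg{\zeta}_{B(0,1)}\lesssim\int_{B(0,1)}g(w)|w|^{1-d}\dd w\lesssim E.
\end{equation}
Since $u\geq0$, the negative part of $L$ has integral $O(E)$ over $B(0,1)$. For small $E$ this forces
\begin{equation}\label{e:Lsize}
|\nabla L|\leq\tfrac54,\qquad\tfrac38\leq L\leq\tfrac{13}8\quad\text{on }B.
\end{equation}
We shall use Taylor's formula in the form
\begin{equation}\label{e:taylor}
|u(y+se)-u(y)-s\,\partial_eu(y)|\leq\int_0^s(s-\sigma)g(y+\sigma e)\dd\sigma,\qquad0<s<t(y,e).
\end{equation}
Its first consequence is that $L$ cannot be large on the complement of $\Omega$.

\begin{lemma}\label{l:ray}
For every $z\in B(0,3)\setminus(\Omega\cup I)$,
\[
\min\{\tfrac38,L(z)\}\lesssim E+\int_{B(0,3)}g(w)|w-z|^{2-d}\dd w.
\]
\end{lemma}

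\begin{proof}
Let $y\in B$, and let $z'$ be the first point outside $\Omega$ on the segment from $y$ to $z$. By \eqref{e:rays}, $z'\notin I$ for almost every $y$, and then $u$ tends to zero at $z'$. So \eqref{e:taylor} gives
\[
u(y)+\nabla u(y)\cdot(z'-y)\leq J(y):=\int_{[y,z]}|w-z|\,g(w)\dd\mathcal H^1(w).
\]
The left side differs from $L(z')$ by at most $4\zeta(y)$. Also, $L(z')\geq\min\{L(y),L(z)\}$. Therefore $\min\{\frac38,L(z)\}\leq J(y)+4\zeta(y)$. Average over $y\in B$, using \eqref{e:zeta} for $\zeta$ and polar coordinates centered at $z$ for $J$.
\end{proof}

\subsection{The case (A1)}
Since $q>d/2$, H\"older's inequality bounds the integral in Lemma \ref{l:ray} by $CE$. Thus $L\leq CE$ on $B(0,3)\setminus(\Omega\cup I)$. As $\Omega$ is reduced, the closure of this set contains $\partial\Omega\cap B(0,3)$.

Let $y\in B$, and let $z$ be a boundary point nearest to $y$. Then $|z|\leq2$, whence
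\[
L(y)-|\nabla L|\,\delta(y)\leq L(z)\leq CE.
\]
For the opposite bound, consider $D=B(y,\delta(y))$. This ball lies in $\Omega\cap B(0,2)$, and $D\cap B$ contains a ball of radius $\frac14$. The Sobolev-Poincar\'e inequality provides an affine function $P$ with $\sup_D|u-P|\lesssim E$. By \eqref{e:zeta}, the average of $|P-L|$ over $D\cap B$ is $O(E)$, and so $\sup_D|u-L|\lesssim E$. Because $u\geq0$,
\[
L(y)-|\nabla L|\,\delta(y)=\inf_DL\geq-CE.
\]
We have shown that $|L-|\nabla L|\delta|\lesssim E$ on $B$. At the origin, this reads $|\nabla L|=1+O(E)$. Hence $|\delta-L/|\nabla L||\lesssim E$ on $B$, and $\alpha(0)\lesssim E$.

\subsection{The case (A2)}
Let $\xi\in\partial\Omega$ with $|\xi|=1$. Integrate the estimate of Lemma \ref{l:ray} against the measure $\mu$ given by \eqref{e:cdc} for $r=\frac1{10}$. This produces a point $z$ with $|z|\leq\frac{11}{10}$ and $L(z)\leq CE$. For small $E$ it follows that $|\nabla L|\geq\frac34$. Together with \eqref{e:Lsize}, this shows that $\Lambda=L/|\nabla L|$ satisfies
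\begin{equation}\label{e:Lambda}
\tfrac3{10}\leq\Lambda\leq2\leq4\delta\quad\text{on }B.
\end{equation}
Let $B'=\{y\in B:\zeta(y)\leq\frac1{10}\}$. By \eqref{e:zeta}, $|B\setminus B'|\lesssim E$. On $B'$,
\begin{equation}\label{e:good}
u\sim|\nabla u|\sim1,\qquad\left|\frac{|\nabla u|^3}{u^3}-\Lambda^{-3}\right|\lesssim\zeta.
\end{equation}

Fix $y\in B'$ and a direction $e$ such that the ray from $y$ misses $I$. Write
\[
t=t(y,e),\qquad\lambda=\frac{(-\partial_eu(y))_+}{u(y)},\qquad T=\min\{t,1/\lambda\}\gtrsim1.
\]
We claim that
\begin{equation}\label{e:exit}
\left|\frac1t-\lambda\right|\leq\frac2{u(y)}\int_0^{2T}g(y+se)\dd s.
\end{equation}
Suppose first that $t\leq1/\lambda$. Letting $s\uparrow t$ in \eqref{e:taylor} gives
\[
0\leq u(y)(1-t\lambda)\leq u(y)+t\,\partial_eu(y)\leq t\int_0^tg(y+se)\dd s,
\]
and \eqref{e:exit} follows. If instead $t>1/\lambda$, set $s_0=\min\{t,2/\lambda\}$ and let $s\uparrow s_0$. The positivity of $u$ yields
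\[
\lambda-\frac1{s_0}\leq\frac1{u(y)}\int_0^{s_0}g(y+se)\dd s.
\]
Since $0\leq\lambda-1/t\leq2(\lambda-1/s_0)$, the claim is proved.

From \eqref{e:exit} and $T\gtrsim1$ we obtain
\[
|t^{-3}-\lambda^3|\leq3T^{-2}\left|\frac1t-\lambda\right|\lesssim\int_0^\infty\frac{g(y+se)}{(1+s)^2}\dd s.
\]
By \eqref{e:rays}, we may integrate this in $e$. As $c_d\int\lambda^3\dd e=|\nabla u(y)|^3/u(y)^3$, \eqref{e:good} leads to
\[
|\mathfrak d(y)^{-3}-\Lambda(y)^{-3}|\lesssim\zeta(y)+\int\frac{g(w)\dd w}{|w-y|^{d-1}(1+|w-y|)^2}.
\]
The integral of the right side over $y\in B$ is at most $CE+C\int g(w)(1+|w|)^{-d-1}\dd w\lesssim E$. By \eqref{e:Lambda} and $m\sim1$, we have $|m-\Lambda|\lesssim|m^{-3}-\Lambda^{-3}|\leq|\mathfrak d^{-3}-\Lambda^{-3}|$ on $B$. Finally, $|m-\Lambda|\lesssim1$ on $B\setminus B'$. Therefore $\avg{m-\Lambda}_B\lesssim E$, and Proposition \ref{p:dom} is proved. \qed

\section{Boundedness of the paraproduct}\label{sec:pp}

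We now study the positive operator $\Pi$. The only property of $\alpha$ used in this section is $0\leq\alpha\lesssim1$.

\subsection{Carleson measures}\label{ss:carl}
In \S\ref{ss:carl}--\ref{ss:pftree}, $\Omega$ is a uniform domain with the CDC. Uniformity means that any $x,y\in\Omega$ are joined in $\Omega$ by a curve of length $\lesssim|x-y|$, at each point of which $\delta$ is bounded below by a multiple of the length of the shorter subarc. Such domains have interior corkscrew points and Harnack chains. They also satisfy the following boundary Harnack principle, due to Aikawa \cite[Thm.\ 1]{Ai}. There is $A_0>1$ such that, if $\xi\in\partial\Omega$, $r$ is small, and $v_1,v_2$ are bounded positive harmonic functions in $\Omega\cap B(\xi,A_0r)$ vanishing quasi-everywhere on $\partial\Omega\cap B(\xi,A_0r)$, then
\begin{equation}\label{e:bhp}
\frac{v_1(x)}{v_2(x)}\sim\frac{v_1(z)}{v_2(z)},\qquad x,z\in\Omega\cap B(\xi,r).
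\end{equation}

Fix a nonzero $0\leq f_0\in C_c^\infty(\Omega)$, and let $h=\G f_0$. Fix a dyadic number $\ell_0$, small in terms of $\Omega$ and of the distance from the support of $f_0$ to $\partial\Omega$. For a dyadic cube $Q$, set
\[
\Sh(Q)=\{x\in Q\cap\Omega:\delta(x)\leq\ell(Q)\},\qquad
\T=\{Q:\ell(Q)\leq\ell_0,\ \Sh(Q)\neq\varnothing\}.
\]
Ordered by inclusion, $\T$ is a finite union of rooted trees. For $Q\in\T$, choose a ball $B_Q\subset\Omega$ of radius $\sim\ell(Q)$, with $\dist(B_Q,Q)\lesssim\ell(Q)$ and $\delta\sim\ell(Q)$ on $B_Q$. These balls have bounded overlap. Let $h_Q$ be the value of $h$ at the center of $B_Q$. By Harnack's inequality, another choice of $B_Q$ gives a comparable value. Finally, define
\[
\dd\nu=\left(\frac{\alpha h}{\delta^2}\right)^p\dd x,\qquad\rho(Q)=\frac{\ell(Q)^{2-\frac dp}}{h_Q}.
\]

\begin{definition}
We say that $\nu$ is a \emph{tree Carleson measure} if $\nu(\Omega)<\infty$ and there is $C>0$ such that
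\begin{equation}\label{e:tree}
\sum_{\substack{Q\in\T\\Q\subset R}}\left[\rho(Q)\,\nu(\Sh(Q))\right]^{p'}\leq C\,\nu(\Sh(R)),\qquad R\in\T.
\end{equation}
\end{definition}

\subsection{The testing condition}

\begin{proposition}\label{p:tree}
Let $\Omega$ be a uniform domain with the CDC, and let $1<p<\infty$. Then $\Pi$ is bounded on $L^p(\Omega)$ if and only if $\nu$ is a tree Carleson measure.
\end{proposition}

The proof rests on two lemmata. The first is \cite[Thm.\ 3]{ARS}; see also \cite[\S4]{DGW}.

\begin{lemma}\label{l:ars}
Let $\rho>0$ and $\mu\geq0$ be functions on a rooted tree, ordered so that the root is largest, and let $1<p<\infty$. The inequality
\[
\sum_P\mu(P)\Big(\sum_{Q\geq P}\rho(Q)c_Q\Big)^p\lesssim\sum_Qc_Q^p
\]
holds for all $c_Q\geq0$ if and only if, for all $R$,
\[
\sum_{Q\leq R}\Big[\rho(Q)\sum_{P\leq Q}\mu(P)\Big]^{p'}\lesssim\sum_{P\leq R}\mu(P)<\infty.
\]
\end{lemma}

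The second expresses $\G f/h$ as a sum along a branch of $\T$. It is a standard type of consequence of \eqref{e:bhp}, and we include the proof.

\begin{lemma}\label{l:green}
Let $Q\in\T$, $x\in\Sh(Q)$ and $y\in\Omega$. Then
\[
\G(x,y)\lesssim\frac{h(x)}{h_Q}\ell(Q)^{2-d}\ \text{ if }|x-y|\geq\ell(Q),\qquad
\G(x,y)\gtrsim\frac{h(x)}{h_Q}\ell(Q)^{2-d}\ \text{ if }y\in B_Q.
\]
\end{lemma}

\begin{proof}
We first record that, for all $x,y\in\Omega$,
\begin{equation}\label{e:Gup}
\G(x,y)\lesssim\begin{cases}|x-y|^{2-d},&d\geq3,\\ \log\left(2+\delta(x)/|x-y|\right),&d=2.\end{cases}
\end{equation}
This is clear for $d\geq3$. For $d=2$, apply the conformal map $z\mapsto1/(z-x)$. The complement of the image of $\Omega$ is a compact subset of the closed disc of radius $1/\delta(x)$, and has logarithmic capacity $\gtrsim1/\delta(x)$ by the CDC. Its Green function with pole at infinity is thus $\lesssim\log(|w|+1/\delta(x))+\log(C\delta(x))$ at the point $w$, which is \eqref{e:Gup}.

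Write $\ell=\ell(Q)$, and let $\epsilon>0$ be a small constant. If $\delta(x)\geq\epsilon\ell$, set $z=x$. Otherwise, let $\xi$ be a boundary point nearest to $x$, and take $z\in\Omega\cap B(\xi,\epsilon\ell)$ with $\delta(z)\gtrsim\epsilon\ell$. In the latter case $y\notin B(\xi,2A_0\epsilon\ell)$ under either hypothesis on $y$, so that \eqref{e:bhp} applies to $\G(\cdot,y)$ and $h$. In all cases,
\[
\frac{\G(x,y)}{h(x)}\sim\frac{\G(z,y)}{h(z)},\qquad h(z)\sim h_Q,\qquad\delta(z)\sim\ell.
\]
If $|x-y|\geq\ell$, then $|z-y|\geq\ell/2$, and \eqref{e:Gup} gives $\G(z,y)\lesssim\ell^{2-d}$. If $y\in B_Q$, comparison with the Green function of a ball gives $\G(\cdot,y)\gtrsim\ell^{2-d}$ on $B_{1/2}(y)$. The super-mean value property carries this bound to $z$ along a Harnack chain.
\end{proof}

\subsection{Proof of Proposition \ref{p:tree}}\label{ss:pftree}
For $x\in\Omega$ with $\delta(x)\leq\ell_0$, let $P(x)$ be the smallest $P\in\T$ with $x\in\Sh(P)$. Set $\mu(P)=\nu(\{x:P(x)=P\})$. Then $x\in\Sh(Q)$ exactly when $P(x)\subset Q$, and $\sum_{P\subset Q}\mu(P)=\nu(\Sh(Q))$. The density of $\nu$ is bounded on $\{\delta>\ell_0\}$. By Lemma \ref{l:ars}, $\nu$ is therefore a tree Carleson measure if and only if
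\begin{equation}\label{e:hardy}
\int\Big(\sum_{Q\in\T}\rho(Q)c_Q\mathbf 1_{\Sh(Q)}\Big)^p\dd\nu\lesssim\sum_{Q\in\T}c_Q^p,\qquad c_Q\geq0.
\end{equation}

Suppose that $\Pi$ is bounded. Given $c_Q\geq0$, let $f=\sum_Qc_Q\ell(Q)^{-d/p}\mathbf 1_{B_Q}$. Bounded overlap gives $\|f\|_p^p\lesssim\sum_Qc_Q^p$, while Lemma \ref{l:green} gives $\G f\gtrsim h\sum_Q\rho(Q)c_Q\mathbf 1_{\Sh(Q)}$. This proves \eqref{e:hardy}.

Conversely, assume \eqref{e:hardy} and let $0\leq f\in L^p(\Omega)$. Put $c_Q=\ell(Q)^{d/p}\inf_{B_Q}\M f$, so that $\sum_Qc_Q^p\lesssim\|f\|_p^p$. Let $\delta(x)\leq\ell_0$. We cover $\Omega$ by the ball $|x-y|<2\delta(x)$ and by the annuli $\ell(Q)\leq|x-y|<2\ell(Q)$, where $Q\supset P(x)$. The last annulus is enlarged to $|x-y|\geq\ell_0$. Using \eqref{e:Gup} on the ball and Lemma \ref{l:green} on the annuli, we get
\[
\G f(x)\lesssim\delta(x)^2\M f(x)+h(x)\sum_{Q\in\T}\rho(Q)c_Q\mathbf 1_{\Sh(Q)}(x).
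\]
Multiply by $\alpha/\delta^2$ and apply \eqref{e:hardy} and the maximal theorem. On $\{\delta>\ell_0\}$, simply use $\Pi f\lesssim\G f$. \qed

\subsection{Extrapolation to smaller exponents}
We return to general bounded open sets.

\begin{proposition}\label{p:down}
If $\Pi$ is bounded on $L^p(\Omega)$ for some $1<p<\infty$, then it is of weak type $(1,1)$, and hence bounded on $L^q(\Omega)$ for $1<q<p$.
\end{proposition}

\begin{proof}
Let $0\leq f\in L^1(\Omega)$ and $\lambda>0$. Let $Q_j$ be the maximal dyadic cubes with $\avg{f}_{Q_j}>\lambda$. Extended by zero, $\G(x,\cdot)$ agrees quasi-everywhere with a subharmonic function on $\R^d\setminus\{x\}$, see \cite{AG}. For $x\notin5Q_j$, this gives $\G(x,y)\lesssim\avg{\G(x,\cdot)}_{3Q_j}$ for almost every $y\in Q_j$. Outside $\bigcup_j5Q_j$ we thus have $\Pi f\lesssim\Pi F$, where
\[
F=f\mathbf 1_{\Omega\setminus\bigcup_jQ_j}+\lambda\sum_j\mathbf 1_{3Q_j\cap\Omega}.
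\]
Duality and the maximal theorem give $\|\sum_j\mathbf 1_{3Q_j}\|_p^p\lesssim\sum_j|Q_j|\leq\|f\|_1/\lambda$. Hence $\|F\|_p^p\lesssim\lambda^{p-1}\|f\|_1$, and Chebyshev's inequality yields $|\{\Pi f>\lambda\}|\lesssim\|f\|_1/\lambda$. The last assertion follows by Marcinkiewicz interpolation.
\end{proof}

\section{Resolution and Sobolev regularity of Green potentials}\label{sec:res}

The main theorem says that the paraproduct is the only obstruction to \eqref{CZ}.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^d$ be a bounded open set, $m$ a gauge, and $1<p<\infty$. For every $0\leq f\in C_c^\infty(\Omega)$,
\begin{equation}\label{e:main}
\|\nabla^2\G f\|_p\lesssim\|f\|_p+\|\Pi f\|_p.
\end{equation}
If $(\Omega,p,m)$ is admissible, then the two sides of \eqref{e:main} are comparable.
\end{theorem}

\begin{cor}\label{cor:char}
If $(\Omega,p,m)$ is admissible, then \eqref{CZ} holds if and only if $\Pi$ is bounded on $L^p(\Omega)$. The latter condition is sufficient for \eqref{CZ} on every bounded open set and for every $1<p<\infty$.
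\end{cor}

\begin{cor}\label{cor:tree}
Let $\Omega$ be a uniform domain with the CDC and $1<p<\infty$. Take $m=\min\{\mathfrak d,4\delta\}$, or, if $p>d/2$, either gauge. Then \eqref{CZ} holds if and only if $\nu$ is a tree Carleson measure.
\end{cor}

\begin{cor}\label{cor:down}
Let $\Omega$ be a bounded open set satisfying \eqref{CZ}. If $p>d/2$, or if $\Omega$ has the CDC, then $(\mathrm{CZ}_q)$ holds for all $1<q<p$.
\end{cor}

\begin{proof}[Proof of the corollaries]
Every nonnegative $f\in L^p(\Omega)$ is the $L^p$ limit of nonnegative test functions $f_j$, and $\G f_j\to\G f$ in $L^p(\Omega)$. Uniform bounds for $\nabla^2\G f_j$ or $\Pi f_j$ pass to the limit by weak compactness or Fatou's lemma. Signed $f$ are handled by linearity. This proves Corollary \ref{cor:char}. Corollary \ref{cor:tree} then follows from Proposition \ref{p:tree}, as sets with the CDC are reduced. For Corollary \ref{cor:down}, pass to the reduced set, and combine Proposition \ref{p:down} with both assertions of Corollary \ref{cor:char}.
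\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:main}
The converse of \eqref{e:main} follows from Proposition \ref{p:dom}, the maximal theorem, and $f=-\Delta\G f$. We turn to \eqref{e:main}. With the notation of Lemma \ref{l:split}, put
\[
u=\G f^\sharp,\qquad H=\M f+\M(\Pi f).
\]
By \eqref{e:split1}, it suffices to show that $\|\nabla^2u\|_p\lesssim\|H\|_p$, and we may assume that $H\in L^p(\Omega)$. Consider the vector fields
\[
X_{ij}=(\partial_i\varrho)\,\partial_j-(\partial_j\varrho)\,\partial_i,\qquad1\leq i,j\leq d,
\]
which annihilate every function of $\varrho$. The argument has three steps.
\begin{enumerate}
\item We approximate $u$ by solutions $u_\tau$ of penalized equations, which vanish to second order at the boundary.
\item We bound $X_{ij}u_\tau/\delta$ in $L^p$, uniformly in $\tau$.
\item We recover the whole Hessian from the $X_{ij}u$ and the equation.
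\end{enumerate}
The second step relies on the following lemma, whose proof is postponed to \S\ref{ss:pflemma}.

\begin{lemma}\label{l:energy}
Let $U\in C^\infty(\Omega)$ with $U/\delta\in L^p(\Omega)$, and let $0\leq F\in L^p(\Omega)$. Suppose that
\[
-(\sgn U)\Delta U\leq F/\delta,\qquad a|U|\leq F\delta\qquad\text{in }\Omega.
\]
Then $\|U/\delta\|_p\lesssim\|F\|_p$.
\end{lemma}

\vskip1mm\noindent\textit{Step 1: Penalization.}
Fix a smooth function $0\leq\chi\leq1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $A=\sup_\Omega|\Delta(\varrho^2)|\lesssim1$. For $\tau>0$ so small that $f^\sharp=0$ on $\{\varrho<\tau\}$, set
\[
K_\tau=A\varrho^{-2}\chi(\varrho/\tau).
\]
Then $K_\tau\geq0$ and $|\nabla^jK_\tau|\lesssim_j\delta^{-2-j}$, uniformly in $\tau$. Also, $(-\Delta+K_\tau)\varrho^2\geq0$ on $\{\varrho<\tau\}$.

For a smooth open set $\Omega'\Subset\Omega$, solve $(-\Delta+K_\tau)v=f^\sharp$ in $\Omega'$ with $v=0$ on $\partial\Omega'$. By the maximum principle, $v$ increases with $\Omega'$ and $0\leq v\leq u$. Applied in $\Omega'\cap\{\varrho<\tau\}$, the maximum principle also gives $v\leq\tau^{-2}\|u\|_\infty\varrho^2$. The limit as $\Omega'\uparrow\Omega$ is a smooth function $u_\tau$ with
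\begin{equation}\label{e:pen}
(-\Delta+K_\tau)u_\tau=f^\sharp,\qquad0\leq u_\tau\leq u\leq\G f,\qquad u_\tau\leq\tau^{-2}\|u\|_\infty\varrho^2.
\end{equation}
For fixed $\Omega'$ and small $\tau$, we have $K_\tau=0$ on $\Omega'$, so $u_\tau$ dominates the Green potential of $f^\sharp$ in $\Omega'$. Hence $u_\tau\to u$ pointwise as $\tau\to0$. By interior estimates, the derivatives converge locally uniformly. We write $u_0=u$ and $K_0=0$.

Apply the interior Schauder estimates \cite[Ch.\ 6]{GT} on $B_{1/6}(y)$, together with local boundedness and \eqref{e:split2}. Uniformly in $\tau\geq0$, they give
\[
\sup_{B_{1/10}(y)}\left(\frac{|\nabla u_\tau|}{\delta}+|\nabla^2u_\tau|\right)\lesssim\frac{\avg{u_\tau}_{B_{1/5}(y)}}{\delta(y)^2}+\avg{f}_{B_{1/5}(y)}.
\]
This has two consequences. For $\tau>0$, the last bound in \eqref{e:pen} shows that $|\nabla u_\tau|/\delta$ is bounded on $\Omega$, with a bound depending on $\tau$ and $f$. Secondly, multiplying by $a$ and using \eqref{e:aalpha} and $u_\tau\leq\G f$, we find that for all $\tau\geq0$,
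\begin{equation}\label{e:errors}
\sup_{B_{1/10}(y)}\left[a\left(\frac{|\nabla u_\tau|}{\delta}+|\nabla^2u_\tau|\right)+f^\sharp+\delta|\nabla f^\sharp|\right]\lesssim H(y).
\end{equation}

\vskip1mm\noindent\textit{Step 2: Tangential derivatives.}
Let $X=X_{ij}$ and $U_\tau=Xu_\tau$. Since $XK_\tau=0$,
\[
(-\Delta+K_\tau)U_\tau=Xf^\sharp-[\Delta,X]u_\tau.
\]
The commutator satisfies
\[
|[\Delta,X]u_\tau|\lesssim|\nabla^2\varrho||\nabla^2u_\tau|+|\nabla^3\varrho||\nabla u_\tau|\lesssim\frac a\delta\left(|\nabla^2u_\tau|+\frac{|\nabla u_\tau|}\delta\right).
\]
Thus \eqref{e:errors} implies, for all $\tau\geq0$,
\begin{equation}\label{e:Ueq}
\sup_{B_{1/10}(y)}|(-\Delta+K_\tau)U_\tau|\lesssim\frac{H(y)}{\delta(y)},\qquad a|U_\tau|\lesssim H\delta.
\end{equation}
As $K_\tau\geq0$, it follows that $-(\sgn U_\tau)\Delta U_\tau\lesssim H/\delta$. For $\tau>0$ the function $U_\tau/\delta$ is bounded, so Lemma \ref{l:energy} applies and gives $\|U_\tau/\delta\|_p\lesssim\|H\|_p$. By Fatou's lemma, the same holds for $U_0=Xu$.

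The interior gradient estimate on $B_{1/10}(y)$, with \eqref{e:Ueq} for $\tau=0$, now yields $|\nabla U_0|\lesssim\M(U_0/\delta)+H$. We conclude that
\begin{equation}\label{e:tang}
\|\nabla X_{ij}u\|_p\lesssim\|H\|_p,\qquad1\leq i,j\leq d.
\end{equation}

\vskip1mm\noindent\textit{Step 3: The full Hessian.}
Denote partial derivatives by subscripts, and set $D_{ijk}=\varrho_iu_{jk}-\varrho_ju_{ik}$. Then
\[
|D_{ijk}-\partial_kX_{ij}u|\lesssim|\nabla^2\varrho||\nabla u|\lesssim H
\]
by \eqref{e:errors}. So $\|D_{ijk}\|_p\lesssim\|H\|_p$ by \eqref{e:tang}. A direct computation shows that
\[
|\nabla\varrho|^2u_{jk}=\sum_i\varrho_iD_{ijk}-\varrho_j\sum_lD_{kll}+\varrho_j\varrho_k\Delta u.
\]
Since $|\Delta u|=f^\sharp\lesssim H$, the right side has $L^p$ norm $\lesssim\|H\|_p$. Finally,
\[
|\nabla^2u|\leq|\nabla\varrho|^2|\nabla^2u|+a|\nabla^2u|,
\]
and the last term is $\lesssim H$ by \eqref{e:errors}. This completes the proof of Theorem \ref{thm:main}. \qed

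\subsection{Proof of Lemma \ref{l:energy}}\label{ss:pflemma}
Let $\phi=\varrho^{1/p'}$ and $\psi=\varrho^{1/p}$. For $\gamma\in\{1/p,1/p'\}$,
\begin{equation}\label{e:super}
-\frac{\Delta\varrho^\gamma}{\varrho^\gamma}=\gamma(1-\gamma)\frac{|\nabla\varrho|^2}{\varrho^2}-\gamma\frac{\Delta\varrho}{\varrho}=\frac1{\varrho^2}\left(\frac1{pp'}+O(a)\right).
\end{equation}
Note also that $\phi^{1-p}\psi=\varrho^{2-p}$. The function $(s,t)\mapsto|s|^pt^{1-p}$ is convex and $C^1$ on $\R\times(0,\infty)$. Approximating it by smooth convex functions, we see that $Y=|U|^p\phi^{1-p}$ satisfies
\[
\Delta Y\geq p|U|^{p-1}(\sgn U)\,\phi^{1-p}\Delta U-(p-1)Y\frac{\Delta\phi}{\phi}
\]
in the sense of distributions in $\Omega$.

Test this inequality against $\psi\chi_s$, where $\chi_s=1-\chi(\varrho/s)\in C_c^\infty(\Omega)$. The terms in which a derivative falls on $\chi_s$ are bounded by $C\int_{\{s\leq\varrho\leq2s\}}|U/\varrho|^p$, which tends to zero with $s$. Therefore
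\[
\int\chi_s|U|^p\varrho^{2-p}\left(-\frac{\Delta\psi}\psi-(p-1)\frac{\Delta\phi}\phi\right)
\leq p\int\chi_s|U|^{p-1}\varrho^{2-p}\frac F\delta+o(1).
\]
Insert \eqref{e:super}, use $a|U|\leq F\delta$ and $\varrho\sim\delta$, and let $s\to0$. The result is
\[
\frac1{p'}\int\left|\frac U\varrho\right|^p\lesssim\int\left|\frac U\varrho\right|^{p-1}F.
\]
The left side is finite, so H\"older's inequality finishes the proof. \qed

\section{The supercritical range}\label{sec:super}

When $p>d$ and the Green function does not vanish too fast at the boundary, the characterization can be stated in terms of the distance function alone. In this section $m=\delta$, and $h=\G f_0$ for a fixed nonzero $0\leq f_0\in C_c^\infty(\Omega)$.

\subsection{A geometric criterion}

\begin{theorem}\label{thm:super}
Let $\Omega$ be a bounded, connected, reduced open set, and let $d<p<\infty$. If
\begin{equation}\label{e:geom}
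\int_\Omega\left(\frac\alpha\delta\right)^p\dd x<\infty,
\end{equation}
then \eqref{CZ} holds. Conversely, \eqref{CZ} implies \eqref{e:geom} provided that $h\gtrsim\delta^s$ for some $s<2-d/p$.
\end{theorem}

\begin{cor}\label{cor:C1}
A bounded $C^1$ domain satisfies \eqref{CZ} with $p>d$ if and only if \eqref{e:geom} holds.
\end{cor}

\begin{remark}
Some lower bound on $h$ is needed for the converse. A planar polygon never satisfies \eqref{e:geom} for $p>2$, because $\alpha$ is homogeneous of degree zero and not identically zero near each vertex. It does satisfy \eqref{CZ} when $\pi/\omega>2-2/p$ for each of its angles $\omega$, see \cite{Gr}. Near a vertex $h$ vanishes to order $\pi/\omega$, so this condition on the angles is exactly the finiteness of the measure $\nu$ in Corollary \ref{cor:tree}.
\end{remark}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:super}]
Both implications use the same barriers. Suppose that $\alpha\delta^{s-2}\in L^p(\Omega)$ for some $s<2-d/p$. Then \eqref{e:aalpha} gives $a\lesssim\delta^\gamma$, with $\gamma=2-s-d/p>0$. Thus $|\nabla\varrho|^2=1+O(\varrho^\gamma)$ and $|\Delta\varrho|\lesssim\varrho^{\gamma-1}$. Fix $0<\kappa<\min\{\gamma,1-d/p\}$. For $\tau$ small enough,
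\begin{equation}\label{e:barrier}
\Delta\left(\varrho^{1+\kappa}\pm\varrho\right)\gtrsim\varrho^{\kappa-1},\qquad\varrho^{1+\kappa}\leq\frac\varrho2\qquad\text{on }\{\varrho\leq\tau\}.
\end{equation}

Assume \eqref{e:geom}, so that \eqref{e:barrier} holds with $s=1$. Let $0\leq f\in C_c^\infty(\Omega)$ with $\|f\|_p=1$. By \eqref{e:split2}, $\|f^\sharp\|_p\lesssim1$ and $f^\sharp\lesssim\delta^{-d/p}\lesssim\varrho^{\kappa-1}$. Also, $\G f^\sharp\lesssim1$ since $p>d/2$. Compare the Green potential of $f^\sharp$ in a smooth set $\Omega'\Subset\Omega$ with a multiple of $\varrho-\varrho^{1+\kappa}$ on $\Omega'\cap\{\varrho<\tau\}$, and let $\Omega'\uparrow\Omega$. This gives $\G f^\sharp\lesssim\delta$, whence $\Pi f^\sharp\lesssim\alpha/\delta$. Estimate \eqref{e:main} for $f^\sharp$, together with \eqref{e:split1}, yields $\|\nabla^2\G f\|_p\lesssim1$. Then \eqref{CZ} follows by density and linearity.

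Conversely, assume \eqref{CZ} and $h\gtrsim\delta^s$. Theorem \ref{thm:main}, applied to $f_0$, shows that $\alpha h/\delta^2\in L^p(\Omega)$. In particular $\alpha\delta^{s-2}\in L^p(\Omega)$, and \eqref{e:barrier} is available. The function $\varrho+\varrho^{1+\kappa}$ is subharmonic on $\{\varrho<\tau\}$ and vanishes on $\partial\Omega$. On the other hand, $h$ is superharmonic, nonnegative, and bounded below on the compact set $\{\varrho\geq\tau\}$. The maximum principle gives $h\gtrsim\delta$. Using $\alpha h/\delta^2\in L^p(\Omega)$ once more, we obtain \eqref{e:geom}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C1}]
Fix $1<s<2-d/p$. There is a circular cone, of half-angle less than $\pi/2$, carrying a positive harmonic function that vanishes on its boundary and is homogeneous of degree $s$. Since $\partial\Omega$ is $C^1$ and compact, a truncated copy of this cone, of fixed height, fits inside $\Omega$ along the inner normal at each boundary point. Comparison in these cones gives $h\gtrsim\delta^s$, and Theorem \ref{thm:super} applies.
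\end{proof}

\end{document}
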